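# The classification of three-dimensional steady Ricci solitons, and ancient flows of bounded girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a three-dimensional flying wing is determined up to scaling by its asymptotic cone angle. Together with work of Brendle and Lai, this completes the classification of three-dimensional steady gradient Ricci solitons, with no noncollapsing or symmetry assumption. We also disprove the conjecture of Bourni, Buttsworth, Lafuente and Langford on uniqueness of ancient Ricci flows of bounded girth, in every dimension $n\ge4$.

## 1. Introduction

Noncollapsed ancient Ricci flows in dimension three have been classified [Br2, BDS]. In the collapsed case several families of solutions have been constructed, but much less is known about uniqueness. We settle two such uniqueness problems.

### Steady solitons

A steady gradient Ricci soliton is a complete Riemannian manifold $(M,g)$ with a function $f$ such that $\operatorname{Ric}=\nabla^2f$. In dimension three it has nonnegative sectional curvature [Ch]. If it is not flat, it is either a quotient of $\mathbb R\times\Sigma$, where $\Sigma$ is Hamilton's cigar, or it has positive curvature. In the latter case its asymptotic cone is a sector of angle $\alpha\in[0,\pi)$, and it is called a *flying wing* if $\alpha>0$.

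The best previous results are the following.

* Brendle [Br1] proved that the Bryant soliton is the only nonflat noncollapsed example.
* Lai constructed $\mathbb Z_2\times O(2)$-symmetric flying wings [L1], and showed that every angle $\alpha\in(0,\pi)$ occurs [L3].
* Lai [L2] proved that $\alpha=0$ characterizes the Bryant soliton, and that every flying wing is $O(2)$-symmetric.

As Lai points out in [L3], what remains for a classification is uniqueness for each angle. This is our main result. Its counterpart for mean curvature flow is due to Hoffman, Ilmanen, Martín and White [HIMW].

**Theorem A.** *Two three-dimensional flying wings with the same asymptotic cone angle are isometric up to scaling.*

**Corollary.** *Up to scaling and isometry, the nonflat three-dimensional steady gradient Ricci solitons are the Bryant soliton, exactly one flying wing for each $\alpha\in(0,\pi)$, and the quotients of $\mathbb R\times\Sigma$. In particular, every flying wing is $\mathbb Z_2\times O(2)$-symmetric.*

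### Ancient flows of bounded girth

Bourni, Buttsworth, Lafuente and Langford [BBLL] constructed an $O(2)\times O(n-1)$-invariant ancient flow on $S^n$ with positive curvature operator and bounded girth. The girth is the min-max length of degree-one sweepouts by loops. They conjectured [BBLL, Conjecture 1.2] that for $n\ge4$ theirs is the only $O(n-1)$-invariant ancient flow with these two properties. This fails even under the full symmetry assumption.

**Theorem B.** *For every $n\ge4$ there are infinitely many $O(2)\times O(n-1)$-invariant ancient Ricci flows on $S^n$ with positive curvature operator and bounded girth, no two of which agree up to isometry, parabolic rescaling and time translation.*

### Method

Ricci flow has no avoidance principle in the usual sense. Our substitute is that harmonic map heat flow between two Ricci flows preserves the 1-Lipschitz condition when the target has nonnegative sectional curvature. This is a variant of an estimate of Lee and Tam [LT].

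For flying wings we show that an error in the Lipschitz constant, concentrated near the edges, can be removed by running the target's clock slightly faster. The total time shift is controlled by the size of the error. This device is modelled on Fife and McLeod's treatment of travelling fronts [FM]. It lets us slide one wing against the other, in the spirit of [BN], until the maps between them are forced to be isometries. To start the argument we prove that the edges of a wing are asymptotic to straight lines.

Sections 2–4 prove Theorem A. Section 5, which is independent of them, proves Theorem B.

## 2. The geometry of a flying wing

### 2.1. Known facts

Let $(M,g,f)$ be a flying wing of angle $\alpha=2\beta$. Put $X=\nabla f$ and let $\Phi_t$ be its flow. We use the following results of Lai [L2, Theorems 1.2 and 1.4–1.7].

* **(W1)** $f$ has a critical point $p$. There is an effective isometric $O(2)$-action fixing a complete unit speed geodesic $\Gamma$ with $\Gamma(0)=p$. On $M\setminus\Gamma$ the metric is a warped product with circle fibres.
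* **(W2)** After scaling, $(M,g,\Gamma(\sigma))$ converges smoothly as $\sigma\to\pm\infty$ to $\mathbb R\times\Sigma$, based at a tip. Here $\Sigma$ has the metric $ds^2+\tanh^2s\,d\theta^2$.
* **(W3)** With this scaling, $R(p)\sin^2\beta=4$.
* **(W4)** $R\le C_N\,d(\cdot,\Gamma)^{-N}$ for every $N$.

We always use this scaling. Set
$$c=2/\sin\beta,\qquad b=c\cos\beta,\qquad s=d(\cdot,\Gamma),\qquad \rho=1+s,\qquad \square=\partial_t-\Delta-\nabla_X .$$
The standard soliton identities read
$$R+|X|^2=c^2,\qquad \square f=-c^2,\qquad \square R=2|\operatorname{Ric}|^2. \tag{2.1}$$

We write $O(\rho^{-\infty})$ for a quantity that is $O(\rho^{-N})$ for every $N$, and $\asymp$ for comparability up to constant factors. The manifold has bounded geometry, by Shi's estimates and the Gromoll–Meyer injectivity radius bound. By (W4) and interpolation, the curvature and all its derivatives are $O(\rho^{-\infty})$. Since $X$ is bounded, the maximum principle for $\square$ holds for bounded functions on finite time intervals.

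The function $f$ is proper, strictly convex and invariant. So $M$ is equivariantly diffeomorphic to $\mathbb R^3$, and
$$g=g_B+\psi^2d\theta^2,$$
where $B\subset M$ is a totally geodesic half-plane with boundary $\Gamma$. If $K_B>0$ denotes its Gauss curvature, then on $B$
$$\nabla^2\psi\le0,\qquad \nabla^2f=K_Bg_B-\frac{\nabla^2\psi}{\psi},\qquad R=2K_B-\frac{2\Delta_B\psi}{\psi},\qquad \int_BK_B\le\pi. \tag{2.2}$$
The last inequality is Cohn-Vossen's, applied to the double of $B$.

For each $S$, Fermi coordinates $(\sigma,s,\theta)$ about $\Gamma$ cover $\{s\le S\}$ outside a compact set. Suppose $\sigma_j\to\pm\infty$, and put $z=|\sigma|-|\sigma_j|$. By (W2), the circle action converges to the rotation of $\Sigma$. By the soliton equation and (2.1), $g$ and $X$ converge to
$$dz^2+ds^2+\tanh^2s\,d\theta^2,\qquad b\,\partial_z+2\tanh s\,\partial_s. \tag{2.3}$$
We call this the *edge limit*.

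### 2.2. Flat coordinates and straight edges

In $\mathbb R^2$ put
$$\mathbf c=(0,c),\qquad e_\pm=(\pm\sin\beta,\cos\beta),\qquad n_\pm=(\mp\cos\beta,\sin\beta).$$
The pairs $(e_\pm,n_\pm)$ are the only two orthonormal bases for which $\mathbf c=be_\pm+2n_\pm$. They have opposite orientations.

**Proposition 2.1.** *There is a diffeomorphism $y=(y_1,y_2):B\setminus\Gamma\to\mathbb R^2$, which we regard as an invariant map on $M\setminus\Gamma$, such that the following hold after adding a constant to $f$. Put $g_\infty=|dy|^2+d\theta^2$.*

*(a) $dy(X)=\mathbf c$ and $g\le g_\infty$. On $\{s\ge1\}$, both $g_\infty-g$ and $f-cy_2$ are $O(\rho^{-\infty})$, with all derivatives.*

*(b) There are constants $k_\pm$ such that, as $\sigma\to\pm\infty$,*
$$y=(|\sigma|+k_\pm)\,e_\pm+(\log\sinh s)\,n_\pm+o(1),$$
*smoothly and uniformly for $s$ in compact subsets of $(0,\infty)$.*

*(c) $d(p,\Gamma(\sigma))\ge|\sigma|-C$.*

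**Proof.** *Step 1: the flat metric.* By (2.3) and positivity of curvature, there is $\kappa>0$ such that $\operatorname{Ric}(\gamma',\gamma')\ge\kappa$ on the first unit of length of every geodesic $\gamma$ leaving $\Gamma$ orthogonally. The flow preserves $\Gamma$, and $\partial_t\Phi_t^*g=2\Phi_t^*\operatorname{Ric}$. Hence, for almost every $t$,
$$\frac{d}{dt}s(\Phi_tx)\ge\kappa\min\{s(\Phi_tx),1\}. \tag{2.4}$$

Together with the curvature decay, this shows that $\Phi_t^*g$ increases, as $t\to\infty$, to a flat $\Phi_t$-invariant metric $g_\infty$ on $M\setminus\Gamma$. The convergence is uniform with all derivatives on each set $\{s\ge\delta\}$. On $\{s\ge1\}$ we have $g_\infty-g=O(\rho^{-\infty})$ with all derivatives.

The metric $g_\infty$ is complete. Indeed, its closed unit balls centred in $\{s\ge2\}$ are compact, and every point is moved into this set by some $\Phi_t$. Its base is therefore a Euclidean plane. Its warping function is positive and affine, hence constant. The constant is the uniform limit of $\psi$ as $s\to\infty$, so it equals $1$ by (2.3). In particular $\psi\le1$.

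For $g_\infty$, the field $X$ is a Killing field of constant length $c$. Choose Euclidean coordinates $y$ with $dy(X)=\mathbf c$. Then $X(f-cy_2)=-R$ and $d(f-cy_2)=(g-g_\infty)(X,\cdot)$. So $(f-cy_2)\circ\Phi_t$ converges to a constant, which we normalize to be zero. Thus
$$f-cy_2=\int_0^\infty R\circ\Phi_t\,dt. \tag{2.5}$$
This proves (a). We remain free to translate $y$, adjusting $f$ accordingly.

In the edge limit, put $r=\log\sinh s$. There $X=b\partial_z+2\partial_r$, and the flat metric is $dz^2+dr^2+d\theta^2$. By the uniform convergence above, $y$ minus suitable constants converges along each end to $ze_\pm+rn_\pm$. The sign is determined by orientation, and is opposite at the two ends. After reflecting $y_1$ if necessary, it is the sign of $\sigma$.

Let $q(\sigma)\in B$ have Fermi coordinates $(\sigma,1)$. We will show that $y(q(\sigma))-\sigma e_+$ converges as $\sigma\to+\infty$. The same argument applies at the other end. Since $n_+$ and $n_-$ are independent, a translation of $y$ then gives (b).

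*Step 2: the horizontal coordinate.* On $B$ put $Z=\psi X+2\nabla\psi$. By (2.2),
$$\operatorname{div}_BZ=\psi R+2\Delta_B\psi=2\psi K_B.$$
For large $\sigma<\sigma'$, consider the region bounded by $\Gamma([\sigma,\sigma'])$, the normal segments to $q(\sigma)$ and $q(\sigma')$, the forward flow lines from these two points, and a segment of $\{y_2=H\}$. Apply the divergence theorem and let $H\to\infty$.

The inward flux through $\Gamma$ is $2(\sigma'-\sigma)$. The outward flux through the top tends to $c\,[y_1(q(\sigma'))-y_1(q(\sigma))]$. Let $J(\sigma)$ be the flux, in the direction of increasing $\sigma$, through the side issuing from $\Gamma(\sigma)$. Along the flow line only $2\nabla\psi=O(\rho^{-\infty})$ contributes. So $J(\sigma)$ converges as $\sigma\to\infty$, by (2.3), (2.4) and dominated convergence.

It follows that $c\,y_1(q(\sigma))-2\sigma+J(\sigma)$ is increasing. It is bounded because $\int_B\psi K_B<\infty$. Hence $y_1(q(\sigma))-\sigma\sin\beta$ converges.

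*Step 3: the vertical coordinate.* For $\sigma\ge0$ put
$$\varepsilon(\sigma)=b-(f\circ\Gamma)'(\sigma),\qquad E(\sigma)=\int_0^\sigma\varepsilon .$$
The function $\varepsilon$ decreases to $0$. Both $f(q(\sigma))-f(\Gamma(\sigma))$ and the integral (2.5) at $q(\sigma)$ converge. With Step 2 this gives
$$y(q(\sigma))=\sigma e_+-(0,E(\sigma)/c)+\text{const}+o(1). \tag{2.6}$$
It remains to bound $E$.

Let $\gamma$ be a minimizing geodesic from $\Gamma(\sigma)$ to $\Gamma(\sigma')$, where $\sigma_0\le\sigma<\sigma'$. After a rotation it lies in $B$. Let $\vartheta$ be its initial angle with $\Gamma'(\sigma)$.

As $\sigma_0\to\infty$, these geodesics leave every compact set, because $M$ contains no line. If $\gamma$ is not an arc of $\Gamma$, it bounds a disc with $\Gamma([\sigma,\sigma'])$. These discs also leave every compact set, since the sublevel sets of $f$ in $B$ are connected and contain $p$. By Gauss–Bonnet and $\int_B K_B<\infty$, the angle $\vartheta$ is uniformly small when $\sigma_0$ is large.

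By (2.2) and $\psi\le1$, the function $f+\psi$ is convex on $B$. Its initial slope along $\gamma$ is $(b-\varepsilon(\sigma))\cos\vartheta+\sin\vartheta$, and its final slope is at most $b$. Therefore
$$\sin\vartheta-b(1-\cos\vartheta)\le\varepsilon(\sigma),$$
and so $\vartheta\le2\varepsilon(\sigma)$. The first variation formula now yields
$$d(\Gamma(\sigma_0),\Gamma(\sigma'))\ge\sigma'-\sigma_0-2\int_{\sigma_0}^{\sigma'}\varepsilon^2. \tag{2.7}$$
On the other hand, $g\le g_\infty$ and (2.6) give
$$d(\Gamma(\sigma_0),\Gamma(\sigma'))\le|y(q(\sigma'))|+C\le\sigma'-\frac{\cos\beta}{c}E(\sigma')+\frac{E(\sigma')^2}{2c^2\sigma'}+C.$$
If $E$ were unbounded, then $\int^{\sigma'}\varepsilon^2$ and $E(\sigma')^2/\sigma'$ would both be $o(E(\sigma'))$, because $\varepsilon\to0$. The last two inequalities would then contradict each other. So $E$ is bounded. Now (2.6) gives (b), and (2.7) gives (c). ∎

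### 2.3. A barrier

Extend $y|_{\{s\ge1\}}$ to a smooth invariant map $Y:M\to\mathbb R^2$ with bounded first and second derivatives. To do this, interpolate to $(|\sigma|+k_\pm)e_\pm$ on $\{\frac12\le s\le1\}$ far along the edges; the remaining region is compact. On all of $M$,
$$\begin{gathered}\|dY\|\le1+O(\rho^{-\infty}),\qquad \nabla^2Y=O(\rho^{-\infty}),\qquad dY(X)=\mathbf c+O(\rho^{-\infty}),\\ f=cY_2+O(\rho^{-\infty}),\qquad Y(\Gamma(\pm\sigma))=\sigma e_\pm+O(1)\quad(\sigma\ge0).\end{gathered} \tag{2.8}$$
Here and below $\|\cdot\|$ is the operator norm.

By Proposition 2.1(b), the function $\min_\pm n_\pm\cdot y$ is bounded on $\{s=1\}$. Every flow line outside $\Gamma$ crosses this set exactly once. Along the flow this function grows at rate $2$, while on $\{s\ge 1\}$ the distance $s$ grows at a rate between $\kappa$ and $c$. So, for a suitable constant $C_0$, the functions $\ell_\pm=n_\pm\cdot Y+C_0$ satisfy
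$$1\le\ell:=\min\{\ell_+,\ell_-\}\asymp\rho,\qquad -\square\ell_\pm=2+O(\rho^{-\infty}). \tag{2.9}$$

**Lemma 2.2.** *There is a smooth function $\phi$ on $M\times[0,\infty)$ with*
$$(\rho+t)^{-4}\le\phi\le C_1(\rho+t)^{-4},\qquad \partial_t\phi\le0,\qquad \square\phi\ge(\rho+t)^{-5}.$$
*In particular, the time-independent function $\chi=\phi(\cdot,0)$ satisfies $\square\chi\ge\rho^{-5}$. The same holds on the edge limit (2.3).*

**Proof.** Put $T=t+L$, with $L\ge1$ to be chosen large. We have
$$\square(\ell_\pm+T)^{-4}=4(\ell_\pm+T)^{-5}\Big(-\square\ell_\pm-1-\frac{5|\nabla\ell_\pm|^2}{\ell_\pm+T}\Big).$$
By (2.9) there are $S$ and $C$, independent of large $L$, such that
$$\square\sum_\pm(\ell_\pm+T)^{-4}\ge2(\ell+T)^{-5}-CT^{-5}\mathbf 1_{\{s\le S\}}.$$
By (W2), we may choose $A$ with $2A|\operatorname{Ric}|^2\ge C$ on $\{s\le S\}$. Put
$$\phi=\sum_\pm(\ell_\pm+T)^{-4}+AT^{-5}R.$$
Then (2.1) gives $\square\phi\ge2(\ell+T)^{-5}-5AT^{-6}R$.

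By (W4), $T^{-5}R\le C(T\ell)^{-5}\le C'(\ell+T)^{-5}$. So $\square\phi\ge(\ell+T)^{-5}$ once $L$ is large, and a constant multiple of $\phi$ has all the stated properties. On the edge limit, use the same proof with $\ell_\pm=1+\log\cosh s$. ∎

## 3. Contracting maps between wings

Let $M$ and $\tilde M$ be flying wings with the same angle, both normalized as in Section 2. They have the same constants $b$ and $c$. Objects on $\tilde M$ carry a tilde, and constants may depend on both wings. "Equivariant" refers to the circle actions, so an equivariant map sends $\Gamma$ into $\tilde\Gamma$.

### 3.1. The flow

For a smooth bounded function $\Lambda(t)$, consider
$$\partial_tF=\tau(F)+dF(X)-\Lambda(t)\,\tilde X\circ F, \tag{3.1}$$
where $\tau$ is the tension field. Modulo the flows of $X$ and $\tilde X$, this is harmonic map heat flow between the two Ricci flows, with the target's clock running at rate $\Lambda$.

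Call a smooth map *regular* if its differential and all covariant derivatives of its differential are bounded. Both manifolds have bounded geometry, and $X,\tilde X$ are bounded with all derivatives. Writing $F=\exp_{F_0}V$ turns (3.1) into a semilinear uniformly parabolic system with bounded coefficients, so the standard theory applies (compare [CZ]). A regular initial map has a unique regular solution for a short time. A bound on $dF$ gives interior bounds on all higher derivatives, and the solution continues as long as $dF$ stays bounded. Equivariance is preserved, by uniqueness.

**Lemma 3.1.** *Let $F$ solve (3.1) between two steady gradient solitons of the same dimension. Let $\lambda=\lambda_1\ge\lambda_2\ge\cdots$ be the singular values of $dF$, so that $dF(v_k)=\lambda_k\tilde v_k$ in suitable orthonormal bases. Then, in the barrier sense,*
$$\square\lambda\le\lambda\sum_{k\ge2}(\lambda_k^2-\Lambda)\,\widetilde{\sec}(\tilde v_1,\tilde v_k). \tag{3.2}$$
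*Suppose moreover that $\Lambda\equiv1$, that $\lambda\le1$, and that the target is simply connected with positive sectional curvature. If $\lambda(x_0,t_0)=1$ at an interior time $t_0$, then $F_{t_0}$ is an isometry.*

**Proof.** The Bochner formula is
$$\Delta dF=\nabla\tau(F)+dF\circ\operatorname{Ric}-\sum_k\widetilde{\operatorname{Rm}}\big(dF(\cdot),dF(v_k)\big)dF(v_k).$$
Differentiate (3.1), using $\nabla X=\operatorname{Ric}$ and $\nabla\tilde X=\widetilde{\operatorname{Ric}}$. The Ricci terms of the domain cancel, leaving
$$(\nabla_t-\Delta-\nabla_X)\,dF=\sum_k\widetilde{\operatorname{Rm}}\big(dF(\cdot),dF(v_k)\big)dF(v_k)-\Lambda\,\widetilde{\operatorname{Ric}}\circ dF.$$
At a given point, extend $v_1$ and $\tilde v_1$ by parallel transport, radially in space and then in time. The smooth function $\langle dF(v_1),\tilde v_1\rangle$ touches $\lambda$ from below. Applying $\square$ to it at that point gives the right side of (3.2).

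Under the additional hypotheses, $\square\lambda\le0$. The strong maximum principle gives $\lambda\equiv1$ for $t\le t_0$, and (3.2) then forces every $\lambda_k$ to equal $1$. So $F_{t_0}$ is a local isometry from a complete manifold to a simply connected one, and hence an isometry. ∎

### 3.2. An a priori bound on displacement

The *displacement* of a map $F:M\to\tilde M$ is
$$u_F=\tilde Y\circ F-Y.$$
If it is bounded, then $\tilde\rho\circ F\asymp\rho$ by (2.9), with constants depending only on $\sup|u_F|$.

**Lemma 3.2.** *Let $F$ be equivariant with bounded displacement. If $\|dF\|\le1+\rho^{-3}$ and $\tilde f\circ F\ge f-A$, then $|u_F|\le C(A)$.*

**Proof.** Constants in this proof may depend on $A$, but not on $F$. Let $W=\{w\in\mathbb R^2:n_\pm\cdot w\ge0\}$ be the sector spanned by $e_+$ and $e_-$. Define $j:W\to B$ by $j(w)=y^{-1}(w+t_1\mathbf c)$, where $t_1$ is fixed so large that $j(W)\subset\{s\ge1\}$.

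By Section 2, the map $j$ is 1-Lipschitz, and every point of $B$ is within bounded distance of $j(W)$. Also $d(j(\sigma e_\pm),\Gamma(\pm\sigma))\le C$ and $\rho(j(w))\asymp1+d(w,\partial W)$. Put $\Psi=F\circ j$. Since $u_F$ is invariant and uniformly Lipschitz, it suffices to bound $\tilde Y(\Psi(w))-w$. We have
$$\|d\Psi\|\le1+C\,(1+d(w,\partial W))^{-3}.$$
This has two consequences.

(i) The image under $\Psi$ of a horizontal or vertical segment of length $l$ has length at most $l+C$.

(ii) $d(\Psi(0),\Psi(\sigma e_\pm))\le\sigma+C$.

For (ii), use the path $\xi\mapsto\xi e_\pm+(0,h(\xi))$ on $[0,\sigma]$, where $h(\xi)=(1+\min\{\xi,\sigma-\xi\})^{2/5}-1$. Its length is at most $\sigma+\frac12\int h'^2$. Both $\int h'^2$ and $\int(1+h)^{-3}$ are bounded independently of $\sigma$.

*The edges.* Write $F(\Gamma(\sigma))=\tilde\Gamma(\nu(\sigma))$. On both wings the potential equals $b|\sigma|+O(1)$ along the axis. So $|\nu(\sigma)|\ge|\sigma|-C$, and $\nu$ has no zero with $|\sigma|>C$. Since $\nu(\sigma)-\sigma$ is bounded, $\nu$ has the sign of $\sigma$ there, and it vanishes somewhere in $[-C,C]$. Hence $d(F(p),\tilde p)\le C$.

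Now (ii) and Proposition 2.1(c) give $|\nu(\sigma)|\le|\sigma|+C$. Thus $|\nu(\sigma)-\sigma|\le C$, which is the required bound for $w\in\partial W$.

*The vertical component.* The hypothesis on $\tilde f\circ F$ gives $\tilde Y_2(\Psi(w))\ge w_2-C$. For the reverse inequality, join $w$ to the point of $\partial W$ below it. Then apply (i), the bound on $\partial W$, and the fact that $\tilde f/c=\tilde Y_2+O(1)$ is 1-Lipschitz.

*The horizontal component.* Let $I$ be the horizontal cross-section of $W$ at height $H$, with endpoints $w_\pm=(\pm H\tan\beta,H)$. By the previous step, $\Psi(I)$ lies in a strip $\{|\tilde Y_2-H|\le C\}$. On this strip,
$$\tilde\rho\asymp1+\big|H\tan\beta-|\tilde Y_1|\big|.$$
So there $|\nabla\tilde Y_1|\le1+m(\tilde Y_1)$ for a function $m\ge0$ with $\int_{\mathbb R}m\le C$. Along any curve in the strip, the change in $\tilde Y_1$ therefore exceeds the length by at most $C$. By (i), for $w\in I$,
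$$|\tilde Y_1(\Psi(w))-\tilde Y_1(\Psi(w_\pm))|\le|w-w_\pm|+C.$$
Since $\tilde Y_1(\Psi(w_\pm))=\pm H\tan\beta+O(1)$, these two inequalities give $|\tilde Y_1(\Psi(w))-w_1|\le C$. ∎

### 3.3. Trading Lipschitz error for lag

Say that $F:M\to\tilde M$ *has lag* $a\in\mathbb R$ if it is regular, equivariant, and
$$u_F=-a\,\mathbf c+O(\rho^{-4}).$$
By (2.8), this implies $\tilde f\circ F-f=-c^2a+O(\rho^{-4})$.

**Proposition 3.3.** *There is a constant $C_*$, depending only on the two wings, with the following property. Suppose that some map $F_0$ has lag $a$ and satisfies $\|dF_0\|\le1+\epsilon\rho^{-4}$, where $\epsilon\ge0$. Then there are*
$$a'\in[\,a,\ a+C_*(\epsilon+\epsilon^2)\,]$$
*and a solution $(G_t)_{t\in\mathbb R}$ of (3.1) with $\Lambda\equiv1$, consisting of regular equivariant maps, such that*
$$\|dG_t\|\le1,\qquad \tilde f\circ G_t\ge f-c^2a',\qquad |u_{G_t}+a'\mathbf c|\le D\rho^{-4}. \tag{3.3}$$
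*The constant $D$ depends only on the wings and on an upper bound for $a'$.*

**Proof.** With $C_1$ from Lemma 2.2, put
$$\Lambda(t)=\big(1+\epsilon C_1(1+t)^{-4}\big)^2,\qquad a(t)=a+\int_0^t(\Lambda-1),\qquad a'=a(\infty).$$
Then $a'$ lies in the stated range, and $\sqrt\Lambda\ge1+\epsilon\phi$. Solve (3.1) starting from $F_0$.

*The Lipschitz bound.* On a compact interval of existence $\lambda$ is bounded. The sectional curvature of $\tilde M$ is nonnegative and bounded, so (3.2) gives
$$\square(\lambda-1-\epsilon\phi)\le C(\lambda-\sqrt\Lambda)_+\le C(\lambda-1-\epsilon\phi)_+.$$
By the maximum principle,
$$\|dF_t\|\le1+\epsilon\phi\le\sqrt\Lambda. \tag{3.4}$$
Hence the solution exists for all $t\ge0$. Its displacement is bounded on finite time intervals, because $\partial_tF$ is.

*The potential.* By the chain rule, (3.4) and (2.1),
$$\square(\tilde f\circ F)=-\Lambda|\tilde X|^2-\operatorname{tr}F^*\widetilde{\operatorname{Ric}}\ge-\Lambda(|\tilde X|^2+\tilde R)=-\Lambda c^2.$$
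So $\tilde f\circ F-f+c^2a(t)$ is a supersolution, and it is initially $O(\rho^{-4})$. Thus, for some $D_0$ depending on $F_0$,
$$\tilde f\circ F_t-f+c^2a(t)\ge-D_0\,\phi. \tag{3.5}$$

*The displacement.* By (3.4) and (3.5), there is $t_0$ such that for $t\ge t_0$,
$$\Lambda\le2,\qquad \|dF_t\|\le1+\rho^{-3},\qquad \tilde f\circ F_t\ge f-c^2a'-1.$$
For these times, Lemma 3.2 bounds $u_{F_t}$ in terms of an upper bound for $a'$ alone.

Put $v=u_{F_t}+a(t)\mathbf c$. The chain rule gives
$$\square v=\Lambda\big(\mathbf c-d\tilde Y(\tilde X)\big)\circ F-\operatorname{tr}F^*\nabla^2\tilde Y+\big(\Delta Y+dY(X)-\mathbf c\big).$$
By (2.8), $|\square v|\le C\Lambda\,(\tilde\rho\circ F)^{-5}+C\rho^{-5}$. Comparing each component of $v$ with multiples of $\pm\chi$ on $[0,t_0]$ gives $|v(\cdot,t_0)|\le D_1\rho^{-4}$, where $D_1$ may depend on $F_0$.

For $t\ge t_0$ we have $|\square v|\le D_2\rho^{-5}$, where $D_2$ depends only on an upper bound for $a'$. Each component therefore satisfies
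$$|v_i(\cdot,t)|\le D_2\,\chi+D_1\,\phi(\cdot,t-t_0). \tag{3.6}$$

By the interior estimates, $F_{t+t_j}$ converges locally smoothly, along some sequence $t_j\to\infty$, to a regular solution $G_t$ with $\Lambda\equiv1$. Since $\phi(\cdot,t)\to0$ uniformly, (3.4)–(3.6) give (3.3). ∎

## 4. Proof of Theorem A

Suppose that $M$ and $\tilde M$ are not isometric.

**Step 1: there is a 1-Lipschitz map of least lag.** Consider the map $M\setminus\Gamma\to\tilde M\setminus\tilde\Gamma$ which is the identity in the coordinates $(y,\theta)$. For large $S$ it sends $\{s\ge S\}$ into $\{\tilde s\ge1\}$. On $\{s\ge S\}$ it is regular and has zero displacement, and its differential has norm at most $1+O(\rho^{-\infty})$.

By Proposition 2.1(b), on $\{S\le s\le S+1\}$ this map is smoothly asymptotic along each edge to a translation $(\sigma,s,\theta)\mapsto(\sigma+\text{const},s,\theta)$ in Fermi coordinates. Far along the edges, interpolate to these translations, and use them on $\{s\le S\}$. This defines an equivariant map outside a compact set. Identify $\tilde M$ equivariantly with $\mathbb R^3$, and extend the map by multiplying it by an invariant cutoff function.

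The result has lag $0$, and its differential has norm at most $1+\epsilon\rho^{-4}$ for some finite $\epsilon$. By Proposition 3.3, the set
$$\mathcal A=\{a:\text{some 1-Lipschitz map }M\to\tilde M\text{ has lag }a\}$$
is nonempty.

By the same proposition with $\epsilon=0$, each $a\in\mathcal A$ is realized by a solution satisfying (3.3) with $a'=a$. These maps send $\Gamma$ onto $\tilde\Gamma$, so $c^2a\ge\min f-\min\tilde f$. Thus $a_*=\inf\mathcal A$ is finite. The constant $D$ is uniform along a minimizing sequence, and we may pass to a limit. We obtain a solution $(G_t)_{t\in\mathbb R}$ satisfying (3.3) with $a'=a_*$.

Put $G=G_0$. Since the wings are not isometric, Lemma 3.1 gives
$$\|dG\|<1\quad\text{everywhere}. \tag{4.1}$$

We claim that $a_*\le0$. In Steps 2 and 3, assume to the contrary that $a_*>0$.

**Step 2: for each $\delta>0$ there is $C_\delta$ such that**
$$G^*\widetilde{\operatorname{Ric}}\le C_\delta\,(g-G^*\tilde g)+\delta\rho^{-4}g. \tag{4.2}$$

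If not, there are points $x_j$ and unit vectors $v_j\in T_{x_j}M$ with
$$\widetilde{\operatorname{Ric}}(dG(v_j),dG(v_j))>j\,(1-|dG(v_j)|^2)+\delta\rho(x_j)^{-4}.$$
The left side is at most $C\rho(x_j)^{-5}$. So $s(x_j)$ is bounded, and
$$|dG(v_j)|\to1,\qquad \liminf_j\ \widetilde{\operatorname{Ric}}(dG(v_j),dG(v_j))>0. \tag{4.3}$$
By (4.1), a subsequence of the $x_j$ diverges along one edge.

Take the edge limit in both wings, centred at the parameters $\sigma(x_j)$. The displacement is bounded, so a subsequence of the recentred solutions converges locally smoothly to a 1-Lipschitz solution of (3.1),
$$(\zeta_t,H_t):\mathbb R\times\Sigma\to\mathbb R\times\Sigma,\qquad t\in\mathbb R.$$
Recall that $\mathbf c=be_\pm+2n_\pm$. By (3.3) and Proposition 2.1(b), there is a constant $k$ such that, for large $s$ and all $t$,
$$|\zeta_t-z-k|+|\log\sinh(s\circ H_t)-\log\sinh s+2a_*|\le C\rho^{-4}. \tag{4.4}$$

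The function $h=\zeta_t-z-k$ is uniformly Lipschitz in space, so $|h|\le C\rho^{-4}$ everywhere. It solves $\square h=0$. Lemma 2.2 gives $|h(\cdot,t)|\le C\phi(\cdot,t-t_0)$ for every $t_0<t$. Letting $t_0\to-\infty$, we find that $\zeta_t=z+k$.

The 1-Lipschitz condition now forces $\partial_zH_t=0$. So $H_t$ is a 1-Lipschitz solution of (3.1) from $\Sigma$ to $\Sigma$. Isometries of $\Sigma$ preserve $s$, so (4.4) and $a_*>0$ show that $H_0$ is not an isometry. By Lemma 3.1, $\|dH_0\|<1$ everywhere.

Thus the only unit vectors whose length is preserved by $(\zeta_0,H_0)$ are $\pm\partial_z$. Their images are $\pm\partial_z$, on which the Ricci tensor vanishes. This contradicts (4.3) and proves (4.2).

**Step 3: sliding.** Fix $\delta=1/(8C_*)$. For small $\eta>0$, the map $F=\tilde\Phi_\eta\circ G$ has lag $a_*-\eta$. Since $\mathcal L_{\tilde X}\widetilde{\operatorname{Ric}}=O(\tilde\rho^{-\infty})$,
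$$\tilde\Phi_\eta^*\tilde g\le\tilde g+2\eta\,\widetilde{\operatorname{Ric}}+C\eta^2\tilde\rho^{-4}\tilde g.$$
Pull this back by $G$ and use (4.2). If $\eta$ is small enough, then
$$F^*\tilde g\le G^*\tilde g+2\eta C_\delta(g-G^*\tilde g)+(2\eta\delta+C\eta^2)\rho^{-4}g\le(1+4\eta\delta\rho^{-4})\,g.$$
So $\|dF\|\le1+\epsilon\rho^{-4}$ with $\epsilon=2\eta\delta\le1$. Proposition 3.3 produces $a'\in\mathcal A$ with
$$a'\le a_*-\eta+4C_*\eta\delta=a_*-\eta/2.$$
This contradicts the definition of $a_*$. Hence $a_*\le0$.

**Step 4: conclusion.** We have found an equivariant map $G:M\to\tilde M$ with bounded displacement, $\|dG\|<1$ and $\tilde f\circ G\ge f$. Exchanging the roles of the wings gives a map $\tilde G:\tilde M\to M$ with the corresponding properties.

Write $\tilde G(G(\Gamma(\sigma)))=\Gamma(\nu(\sigma))$. Then $\nu(\sigma)-\sigma$ is bounded, $|\nu'|<1$, and
$$f(\Gamma(\nu(\sigma)))\ge f(\Gamma(\sigma)).$$
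The function $\nu$ has a zero. Since $p$ is the unique minimum of $f$, it can vanish only at $0$. So $\nu(0)=0$ and $\nu>0$ on $(0,\infty)$. As $f\circ\Gamma$ is strictly increasing there, $\nu(\sigma)\ge\sigma$ for $\sigma>0$. This contradicts $|\nu'|<1$ and proves Theorem A. ∎

The Corollary follows from Theorem A and the results quoted in the introduction.

## 5. Proof of Theorem B

The idea is to cap off the product of a Bryant soliton and a circle far from the soliton's centre, and to show that the curvature at the centre persists under the flow. Notation in this section is independent of that above. In particular, $\square=\partial_t-\Delta$ now.

Put $k=n-2\ge2$. An $O(2)\times O(n-1)$-invariant metric on $S^n$ has the form
$$g=ds^2+\psi^2d\theta^2+\varphi^2g_{S^k},\qquad 0\le s\le\ell.$$
At the *waist* $s=0$ we have $\varphi=\psi_s=0$ and $\varphi_s=1$. At the *tip* $s=\ell$ we have $\psi=\varphi_s=0$ and $\psi_s=-1$. The eigenvalues of the curvature operator are
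$$K_0=-\frac{\psi_{ss}}\psi,\qquad K_1=-\frac{\varphi_{ss}}\varphi,\qquad K_2=-\frac{\psi_s\varphi_s}{\psi\varphi},\qquad L=\frac{1-\varphi_s^2}{\varphi^2}.$$
Ricci flow reads (see [BBLL, §2])
$$\partial_t\,ds=-(K_0+kK_1)\,ds,\qquad \psi_t=-(K_0+kK_2)\psi,\qquad \varphi_t=-(K_1+K_2+(k-1)L)\varphi. \tag{5.1}$$
When the curvature is nonnegative, $\psi$ and $\varphi$ are concave, $\psi_s\le0$, and $0\le\varphi_s\le1$.

### Initial metrics

Fix $\mu\in(0,1]$. Let $dr^2+\varphi_N(r)^2g_{S^k}$ be the $(n-1)$-dimensional Bryant soliton $N$, with potential $f_N$, scaled so that $R_N+f_N'^2=\mu^2$. It has positive curvature operator. The spherical component of the soliton equation gives
$$\mu\,\varphi_N\varphi_N'\ge f_N'\varphi_N\varphi_N'\ge(k-1)(1-\varphi_N'^2)\ge1-\varphi_N'.$$
So $\varphi_N'\ge1/(1+\mu\varphi_N)$.

Fix a smooth concave function $\psi_0:[0,\infty)\to[0,1]$ which equals $\sin x$ near $0$, equals $1$ on $[2,\infty)$, and satisfies $\psi_0'\le-C\psi_0''/\psi_0$. For the last condition, it suffices that $\psi_0''<0$ on $(0,2)$ and that $\psi_0'=e^{-1/(2-x)}$ just below $2$. For large $\ell_0$, define a smooth metric on $S^n$ by
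$$\psi(s)=\psi_0(\ell_0-s),\qquad r(s)=\int_0^s\psi,\qquad \varphi(s)=\varphi_N(r(s)).$$
Its curvatures satisfy
$$K_0\ge C^{-1}|\psi_s|,\qquad K_1\ge\psi^2K_1^N,\qquad K_2\ge0,\qquad L\ge L^N, \tag{5.2}$$
and all four are positive at the tip.

The Ricci flow from this metric has positive curvature operator for $t>0$ [H1], and it shrinks to a round point [BW]. It satisfies $\psi\le1$ throughout. We now prove three estimates, with constants independent of $\ell_0$ and $\mu$.

**Lemma 5.1.** *At the waist, $R\ge c_0\mu^2$ at all times, where $c_0>0$.*

**Proof.** At time zero, the Hessian of $f_N(r)$ has eigenvalues
$$\psi^2f_N''+f_N'\psi_s,\qquad f_N'\psi_s,\qquad \psi^2f_N'\varphi_N'/\varphi_N.$$
The soliton equation says that $f_N''=kK_1^N$ and $f_N'\varphi_N'/\varphi_N=K_1^N+(k-1)L^N$. By (5.2) and $0\le f_N'\le1$, there is a fixed $\delta\in(0,1]$ such that $u=\delta f_N(r)$ satisfies
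$$-\operatorname{Ric}\le\nabla^2u\le\operatorname{Ric}. \tag{5.3}$$
Also $R+|\nabla u|^2\ge2K_0+\delta^2\mu^2\psi^2\ge c_0\mu^2$, since $K_0=1$ where $\psi$ is small.

Let $u$ evolve by the heat equation. Both $\operatorname{Ric}$ and $\nabla^2u$ solve the Lichnerowicz heat equation, which preserves nonnegativity when the sectional curvature is nonnegative. So (5.3) persists. (Brendle [Br1] uses $\operatorname{Ric}$ as a barrier in a similar way.) Hence
$$\square(R+|\nabla u|^2)=2\langle\operatorname{Ric}-\nabla^2u,\ \operatorname{Ric}+\nabla^2u\rangle\ge0.$$
The lemma follows from the maximum principle, since $\nabla u=0$ at the waist by symmetry. ∎

**Lemma 5.2.** *At all times, $\varphi_s\ge\psi/(1+\mu\varphi)$.*

**Proof.** Put $w=\varphi_s/\psi$ and $q=1/(1+\mu\varphi)$. Then $w\ge q$ initially, and at the waist $w\ge1=q$ at all times. Define
$$\mathcal L=\partial_t-\partial_s^2-\Big(3\frac{\psi_s}\psi+(k-2)\frac{\varphi_s}\varphi\Big)\partial_s,\qquad V=2K_2+(k-1)L.$$
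From (5.1) we compute
$$\mathcal Lw=Vw,\qquad \mathcal L\varphi=(2K_2-(k-1)L)\varphi-(k-2)\varphi_s^2/\varphi.$$
Since $\mathcal Lq=-\mu q^2\mathcal L\varphi-2\mu^2q^3\varphi_s^2$ and $K_2\ge0$,
$$\mathcal Lq-Vq\le-(k-1)Lq^2+(k-2)\mu q^2\varphi_s^2/\varphi.$$
Where $w<q$ we have $\varphi_s^2\le q$, and so $L\ge(1-q)/\varphi^2=\mu q/\varphi$. There the right side is negative, and $\mathcal L(w-q)\ge V(w-q)$.

The coefficient $V$ is bounded on compact time intervals. At the tip, $w-q$ is smooth and even, and $\mathcal L$ acts on it as $\partial_t-4\partial_s^2$. The maximum principle therefore gives $w\ge q$. ∎

Put
$$m=\int_0^s\psi\,ds,\qquad a(t)=\int_0^\ell\psi\,ds,\qquad h(t)=\psi(0,t).$$
Lemma 5.2 and (5.1) give
$$m\le\varphi+\varphi^2/2,\qquad a'\le-2\int_0^\ell K_0\psi\,ds=-2. \tag{5.4}$$

**Lemma 5.3.** *At all times, $h^2\ge1-Ce^{-a}$.*

**Proof.** Put $\varrho=a-m$. By (5.1), $\varrho_t\le-2-2\psi_s$, while $\Delta\varrho=-2\psi_s-k\psi\varphi_s/\varphi$. So $\square\varrho\le-2+k/\varphi$. Define
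$$H=2e^{2-a}\cosh m=e^2(e^{-\varrho}+e^{\varrho-2a}),\qquad H_1=2e^{2-a}\sinh m.$$
The function $H$ is smooth on $S^n$. Since $a'<0$,
$$\square H\ge H_1(2-k/\varphi)-H\psi^2\ge H(1-\psi^2)-C_2e^{-a}.$$
For the second inequality, note that $H-H_1\le2e^{2-a}$. Also, by (5.4), $kH_1/\varphi\le Ce^{-a}$ wherever $\varphi\le k$.

Let $Q=\psi^2+H+C_2e^{-a}$. By (5.1), $\square\psi^2=-4\psi_s^2$. Together with $a'\le-2$, this gives
$$\square Q\ge-4\psi_s^2+H(1-\psi^2)+C_2e^{-a}.$$
We have $H>1$ wherever $\varrho\le2$. So $Q>1$ initially, and $Q>1$ at the tip at all times.

Suppose $Q=1$ somewhere for a first time. At that point $Q_s=0$, so
$$4\psi_s^2=H_1^2\le H^2\le H(1-\psi^2).$$
Then $\square Q>0$ there, which is impossible. So $Q>1$ always. Evaluating at the waist proves the lemma. ∎

### The ancient limit

We use Perelman's estimate [P, Corollary 11.6]. Consider a complete $d$-dimensional Ricci flow on $[0,T]$ with nonnegative curvature operator, and suppose $\operatorname{vol}B_t(x_0,r_0)\ge v\,r_0^d$ for all $t$. Then
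$$R\le C(d,v)\,(r_0^{-2}+t^{-1})\quad\text{on }B_t(x_0,r_0/4). \tag{5.5}$$

By Lemma 5.3, fix $a_0\ge2$ such that $h\ge\frac12$ whenever $a\ge a_0$. For large $\ell_0$, let $T$ be the time at which $a=a_0$. It exists because $a\to0$ at extinction.

For $t\le T$ we have $\ell\ge a\ge2$. By concavity, $\psi\ge\frac14$ on $\{s\le1\}$. By (5.4), the volume of $\{s\le1\}$ is then bounded below by a positive constant. At time $T$, concavity also gives $\ell\le2a_0/h\le4a_0$, so the diameter is bounded.

Apply (5.5) at a point of the waist, with a fixed large $r_0$. It gives $R(\cdot,T)\le C(1+T^{-1})$ on all of $S^n$. By Hamilton's Harnack inequality [H2], $tR$ is nondecreasing in $t$. Therefore
$$R(\cdot,t)\le C(1+T)/t\qquad(0<t\le T). \tag{5.6}$$

It follows that $T\to\infty$ as $\ell_0\to\infty$. Otherwise we would have $R\le C/t$ along a sequence. The distance distortion estimate $\partial_td_t\ge-Ct^{-1/2}$ of [P, Lemma 8.3] would then bound $\ell_0$.

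By (5.6), the curvature is uniformly bounded on $[T/2,T]$. At time $T$ the diameter is bounded above and the volume below. Translate $T$ to $0$, and use the ratio $s/\ell$ at that time as a fixed radial coordinate. By Shi's estimates, a subsequence converges smoothly to an invariant ancient flow $g_\mu(t)$, $t\le0$, on $S^n$. It has nonnegative curvature operator and $\psi\le1$, and it satisfies (5.4) and Lemmas 5.1–5.3.

The circle orbits form a degree-one sweepout by loops of length at most $2\pi$, so the girth is bounded.

At the tip, $L>0$, and $K_1=K_2>0$ by Lemma 5.2. By Hamilton's strong maximum principle [H1], the image of the curvature operator is a parallel Lie subalgebra of $\mathfrak{so}(n)$. At the tip it contains every coordinate bivector except possibly the one belonging to $K_0$, and these generate $\mathfrak{so}(n)$. So the curvature operator is positive.

### Distinguishing the solutions

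Define
$$I(g_\mu)=\lim_{t\to-\infty}h(t)^2\,R(\text{waist},t).$$
As $t\to-\infty$ we have $a\to\infty$, so $h\to1$ and $\ell\to\infty$. The scalar curvature is monotone in time by the Harnack inequality. So the limit exists, and $I(g_\mu)\ge c_0\mu^2$ by Lemma 5.1.

By concavity, $\psi\to1$ at bounded distance from the waist. A backward limit based at the waist is therefore the product of a circle with a complete ancient flow of dimension $n-1$, on which $\varphi_s\ge1/(1+\mu\varphi)$. In that factor, the central ball of radius $1/\mu$ has volume at least $v(n)\mu^{1-n}$ at all times. Applying (5.5) to it, we conclude that
$$c_0\mu^2\le I(g_\mu)\le C\mu^2. \tag{5.7}$$

The number $I$ is unchanged by parabolic rescaling and time translation. To see that it is also an isometry invariant, note that a homogeneous metric of our form has constant $K_0,K_1,K_2,L$. It is then round, by the smoothness conditions at the waist and tip. Our metrics are not round at very negative times, since $h\le1$ and $\ell\to\infty$. So the orbits of the identity component of their isometry group are the level sets of $s$, and the waist is the only one-dimensional orbit.

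By (5.7), $I(g_\mu)$ takes infinitely many positive values as $\mu\to0$. This proves Theorem B. The solution of [BBLL] has a flat backward limit at its waist, so it has $I=0$ and is not among these flows. ∎
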